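\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}{Definition}
\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\CP}{\mathbb{CP}^2}
\newcommand{\SU}{{\rm SU}_3}
\newcommand{\f}{\mathfrak f}
\newcommand{\J}{\mathcal J}
\newcommand{\HH}{\mathcal H}
\newcommand{\e}{\varepsilon}
\newcommand{\tr}{\operatorname{Tr}}
\renewcommand{\d}{\mathrm d}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title[Density of compact minimal Lagrangian surfaces]{Density of compact minimal Lagrangian surfaces in the complex projective plane}
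\author{Claude}
\date{Autonomous unpublished manuscript}
\pagestyle{plain}

\begin{abstract}
The five real forms of the affine Kac-Moody algebra of type $A_2^{(2)}$ give five classes of integrable surfaces. Apart from the ellipsoids, compact surfaces occur in only one of them, the minimal Lagrangian surfaces in $\CP$. The known compact examples of genus greater than one belong to a few special families.

In this paper we prove a Runge type theorem: every compact piece with boundary of an oriented minimal Lagrangian surface in $\CP$ is a smooth limit of pieces of closed minimal Lagrangian surfaces.

Moreover, the closed surfaces can be chosen with embedded Legendrian lifts. Thus the links of special Lagrangian cones in $\C^3$ with an isolated singularity approximate every compact special Legendrian surface with boundary in $S^5$.
\end{abstract}
\maketitle

\section*{Introduction}
Each real form of the affine Kac-Moody algebra of type $A_2^{(2)}$ governs a class of surfaces \cite{DFKW}. These are the minimal Lagrangian surfaces in $\CP$ and in $\mathbb{CH}^2$, the definite and the indefinite affine spheres, and, as Dorfmeister and Kobayashi \cite{DK} have shown, the timelike minimal Lagrangian surfaces in $\mathbb{CH}^2_1$. This correspondence allows one to construct simply connected surfaces by the loop group method \cite{DPW}. Surfaces with topology require in addition the solution of a monodromy problem \cite{DM}. One would like to know how much of the local theory survives this step, and in particular which local solutions can be seen on a closed surface. Apart from the ellipsoids, closed surfaces exist only in the case of $\CP$, see Remark \ref{rm:forms}. In that case they correspond to special Lagrangian cones in $\C^3$, and a cone has an isolated singularity when its link in $S^5$ is embedded.

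Minimal Lagrangian tori in $\CP$ are described by spectral data \cite{McIn}, and they come in families of every dimension \cite{CM}. Haskins and Kapouleas \cite{HK} constructed immersed links of every odd genus and of genus four. The first embedded links of genus greater than one were found recently by Heller, Ouyang and Pedit \cite{HOP}, who solved the monodromy problem on the Fermat curves of large degree. All these surfaces are of finite type or arise from particular symmetric models.

In this paper we show that the closing conditions and embeddedness together impose no local restriction at all. More precisely, \emph{every minimal Lagrangian immersion of an open oriented surface into $\CP$ can be approximated, smoothly on any compact subset, by closed minimal Lagrangian surfaces whose Legendrian lifts are embedded} (Theorem \ref{thm:main}). No assumption is made on the topology, the size or the symmetries of the given piece. We do not control the genus of the closed surfaces.

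The proof is by gluing. We extend the given piece to a closed Legendrian surface, and we absorb its failure to be minimal by attaching a large number of special Legendrian spheres. Grafting of this kind goes back to Taubes \cite{T} and Donaldson \cite{Don}, and Gournay \cite{Gou} used it to prove a Runge theorem for pseudo-holomorphic maps. That theorem needs unobstructed spheres, whereas each of our spheres has a five-dimensional obstruction space. We remove the obstructions by connecting each sphere, through a finite tree of spheres, to a mirror image of the whole configuration. The price is monodromy in a maximal torus of $\SU$. This monodromy can be prescribed freely and made finite, in analogy with the rationality conditions for tori. Finally, a finite monodromy group of large order produces many sheets which might meet. We separate them by small cross-caps, whose influence on the surface is logarithmically weak and therefore allows a very fine adjustment.

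Spheres joined by Lagrangian catenoids are also the building blocks in \cite{HK}. Our use of Jacobi fields with logarithmic poles follows Kapouleas \cite{Kap}, and the coercivity produced by many small holes is the effect studied by Cioranescu and Murat \cite{CiM}.

\section{Special Legendrian surfaces and twisted surfaces}
In this section we fix the notation and introduce twisted surfaces. These are closed Legendrian surfaces with monodromy in a torus and with one antiunitary symmetry.

\subsection{Legendrian lifts}
Let $\langle\,,\rangle$ be the Euclidean inner product of $\C^3$, let $\eta=\langle \d z,iz\rangle$ be the contact form of $S^5$, and put $\HH=\ker\eta$. We work in
\[
N=S^5/\Z_3
\]
and compute with local lifts to $S^5$. The \emph{angle} $\theta$ of a Legendrian plane $V\subset\HH_z$ with orthonormal basis $v_1,v_2$ is defined by $e^{i\theta}=\det(z,v_1,v_2)$. It is defined modulo $2\pi$ if $V$ is oriented, and modulo $\pi$ otherwise. Planes and immersed Legendrian surfaces with $\theta\equiv0$ modulo $\pi$ are called \emph{special}, and we orient them by $\theta=0$.

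The following facts are standard, see \cite{HK,DM,HOP}. An oriented minimal Lagrangian immersion into $\CP$ has a unique Legendrian lift to $N$ with $\theta=0$. Conversely, a special surface in $N$ is real analytic and projects to a minimal Lagrangian surface, and the cone over its preimage in $S^5$ is special Lagrangian.

The special planes at $z$ form a two-sphere. Each of them is tangent to exactly one \emph{special sphere} $g(S^5\cap\R^3)$, $g\in\SU$. If $V\ne V'$ are special planes at $z$, then the normal form of a pair of Lagrangian planes gives an orthonormal basis of $V$ with
\begin{equation}\label{eq:pair}
V'=\operatorname{span}_\R\{e^{i\varphi}v_1,\,-e^{-i\varphi}v_2\},\qquad \sin\varphi\neq0 .
\end{equation}
In particular $V\oplus V'=\HH_z$.

\subsection{Normal graphs}\label{ssc:graph}
Let $\f$ be a Legendrian immersion with induced metric $g$ and cubic form $A_{jkl}=\langle\partial_j\partial_k\f,i\partial_l\f\rangle$. For a function $u$ with small differential we define the \emph{normal graph}
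\begin{equation}\label{eq:graph}
\f_u=e^{iu}\Big(\sqrt{1-|v|^2}\,\f+i\,\d\f(v)\Big),\qquad
2\sqrt{1-|v|^2}\,g(v,\cdot)-A(v,v,\cdot)=\d u .
\end{equation}
The second equation determines the vector field $v$ pointwise, and it is equivalent to $\f_u^*\eta=0$. Thus \eqref{eq:graph} is a local contactomorphism from a neighbourhood of the zero section of the $1$-jet bundle into $N$. The construction commutes with unitary maps, and with antiunitary maps if $u$ is replaced by $-u$. Differentiating the determinant we obtain
\begin{equation}\label{eq:angle}
2\theta(\f_u)=2\theta(\f)+\J u+\mathcal R(u),\qquad \J=\Delta+6,
\end{equation}
where $\mathcal R$ vanishes to second order. Solutions of $\J u=0$ on a special surface are called \emph{Jacobi fields}. The Hamiltonian $\eta(\dot\f)$ of a variation through special surfaces is a Jacobi field.

We will also use other charts in which $\eta=\d a-y\cdot\d x$ and the given surface is $\{y=0,\,a=0\}$. The transition to the chart \eqref{eq:graph} changes $x$ by $O(|y|)$ and $a$ by $O(|y|^2)$. Therefore
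\begin{equation}\label{eq:charts}
\{a=h(x),\ y=\d h\}\ \text{ is the normal graph of }\ h+O(|\d h|^2).
\end{equation}

Our surfaces will depend on a small parameter $\e$, and we put $L=\log(1/\e)$. The constants in $\lesssim$, $\asymp$ and $O(\cdot)$ do not depend on $\e$. Each surface will carry a \emph{scale} $\rho$ with $\e\lesssim\rho\lesssim1$. By this we mean that $\rho^{-2}g$ has uniformly bounded geometry, and that $\d\log\rho$ and $\rho^{-2}A$ are bounded with all derivatives in this metric. We write $\|\cdot\|_k$ for the $C^{k,1/2}$-norm of $\rho^{-2}g$. The function $\theta(\f_u)-\theta(\f)-3u$ is a universal smooth function of $v$, $\nabla v$ and $A(v,\cdot,\cdot)$. Hence, on any unit ball of $\rho^{-2}g$ on which $\rho^{-2}\|u\|_{k+2}$ and $\rho^{-2}\|u'\|_{k+2}$ are small,
\begin{equation}\label{eq:quad}
\|\rho^2(\mathcal R(u)-\mathcal R(u'))\|_k\lesssim\rho^{-2}\big(\|u\|_{k+2}+\|u'\|_{k+2}\big)\|u-u'\|_{k+2}.
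\end{equation}

\subsection{Twisted surfaces}
Let $T$ be the diagonal torus of $\SU/\Z_3$ and $\mathfrak t$ its Lie algebra. It acts freely on the complement $N^*\subset N$ of the three coordinate circles. Put
\[
\kappa(z)=-\bar z,\qquad \Pi(z)=z_1z_2z_3,\qquad \mu_\xi(z)=\eta(\xi z)\quad(\xi\in\mathfrak t).
\]
The moment map $\mu:N\to\mathfrak t^*$ has the components $|z_j|^2-\frac13$ and is invariant under $T$ and $\kappa$. Since $T$ preserves angles, $\mu_\xi$ is a Jacobi field on every special surface.

Each $t\kappa$, $t\in T$, is an antiunitary involution. It changes the signs of $\eta$ and of $\theta$ modulo $\pi$, and its fixed set is a Legendrian sphere of angle $\pi/2$. A point $z$ is fixed by some $t\kappa$ if and only if $\Re\Pi(z)=0$. It is mapped to $-z$ by some $t\kappa$ if and only if $\Im\Pi(z)=0$.

\begin{Definition}
A \emph{twisted surface} consists of a closed surface $\Lambda$, an involution $\iota$ without fixed points, a finite $\iota$-invariant family of disjoint two-sided circles, called \emph{seams}, and a Legendrian immersion $\f$ of the complement of the seams into $N$. We require:
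\begin{enumerate}
\item $\f\circ\iota=\kappa\circ\f$, and $\iota$ exchanges the two sides of any seam which it preserves.
\item Near each seam, $\f$ extends to an immersion after it has been composed, on one side, with a constant element of $T$. This element is called the \emph{jump}.
\end{enumerate}
A function $u$ on $\Lambda$ is \emph{odd} if $u\circ\iota=-u$. The twisted surface is \emph{nondegenerate} if it is special and has no odd Jacobi field except $0$.
\end{Definition}

The metric, the angle and $\mu$ are smooth on $\Lambda$, and $\theta$ is odd. The normal graph of an odd function is a twisted surface with the same jumps. Choosing one seam in each $\iota$-orbit, we regard the jumps as a point of $T^m$. A nondegenerate surface has an odd Green function $G$, defined by $\J G(\cdot,p)=\delta_p-\delta_{\iota p}$, and $G$ is symmetric.

\begin{Lemma}\label{lm:deform}
A nondegenerate twisted surface with jumps $t^0\in T^m$ belongs to a smooth family $\f_t$ of nondegenerate twisted surfaces, where $\f_t$ has the jumps $t$ and $t$ ranges over a neighbourhood of $t^0$.
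\end{Lemma}
\begin{proof}
Take a one-sided collar of a seam, disjoint from its image under $\iota$. For $t'\in T$ near $1$, the surface $t'\f$ is a reparametrized normal graph over this collar. Cutting off the graph function and the reparametrization, we interpolate between $t'\f$ near the seam and $\f$ away from it. We make the symmetric change on the image of the collar. This gives twisted surfaces with all nearby jumps. Now we solve $\theta=0$ by odd normal graphs, using \eqref{eq:angle} and the implicit function theorem.
\end{proof}

If one jump is varied in the direction $\xi\in\mathfrak t$, then the Hamiltonian of the variation is an odd Jacobi field with the discontinuity $\pm\mu_\xi$ across the seams of the corresponding $\iota$-orbit. It is smooth elsewhere.

\section{Special spheres and their supports}
In this section we construct the trees of spheres which will remove the obstructions. Their leaves carry discs which will be used in Section \ref{sc:closing} to achieve embeddedness.

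\subsection{Control discs}
If $\f(s)\in N^*$ and $\Re\Pi(\f(s))=0$, then there is a unique $t_s\in T$ such that $t_s\kappa$ fixes $\f(s)$.

\begin{Definition}
A closed disc $D$ in a special surface is a \emph{control disc} if
\begin{enumerate}
\item $\Re\Pi\circ\f$ vanishes on $\partial D$, and its differential does not vanish there,
\item for no $s\in\partial D$ is the tangent plane at $s$ invariant under $t_s\kappa$,
\item $\mu$ is not constant on $\partial D$,
\item the first Dirichlet eigenvalue of $D$ is greater than $6$.
\end{enumerate}
The points $s\in\partial D$ with $\mu(s)\ne0$ are called \emph{sites}. In a twisted surface we also require that $D$ is disjoint from $\iota D$ and from the seams.
\end{Definition}
Note that (1) implies $\f(\partial D)\subset N^*$. By analyticity, all but finitely many points of $\partial D$ are sites. Control discs persist under small perturbations of the surface.

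\begin{Lemma}\label{lm:leaf}
There is a nonempty open set $\mathcal S_0$ of special spheres $S$ with the following properties. The cubic form $\Im\Pi|_S$ is nonsingular, $t\kappa S\neq S$ for all $t\in T$, and $S$ has a control disc $D_S$ which lies in an open octant and depends continuously on $S$.
\end{Lemma}
\begin{proof}
Let $g\in\SU$ have the entries $3^{-1/2}e^{2\pi ijk/3}e^{i\varphi_k}$, $0\le j,k\le2$, where $(\varphi_k)=(\frac\pi4,\frac\pi8,\frac\pi8)$. For $x=(x_0,x_1,x_2)\in\R^3$ we have
\[
3^{3/2}\,\Pi(gx)=\sum_k e^{3i\varphi_k}x_k^3-3i\,x_0x_1x_2 .
\]
The real part is a Fermat cubic. The imaginary part has the form $ax_0^3+bx_1^3+cx_2^3-3x_0x_1x_2$ with $abc\ne0,1$. So both are nonsingular, and by analyticity the same holds for an open dense set of spheres.

Let $S$ be in this set. If $t\kappa S=S$, then the involution $t\kappa$ has an eigenspace of dimension at least two in the real span of $S$. Then one of the two cubic curves contains a line, which is impossible. Moreover, $|z_1|^2$ is a nonzero quadratic form of rank at most two on this span. Its level sets in $S$ are therefore conics, and it is not constant on any arc of the cubics.

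It remains to find the disc. Let $B$ be the matrix with zeros on the diagonal and ones elsewhere, and take $g=\exp(i\e_0B)$ with small $\e_0>0$. For $x_0=0$ we compute
\[
\Re\Pi(gx)=-\e_0^2(x_1+x_2)\big(x_1^2+x_2^2+\tfrac12x_1x_2\big)+O(\e_0^3).
\]
Thus $\Re\Pi$ is negative on the boundary of the positive octant, and it is positive at the centre. For nearby spheres with nonsingular cubics the octant therefore contains an oval of $\{\Re\Pi=0\}$. This oval bounds a control disc, because the first Dirichlet eigenvalue of the octant is $12$.
\end{proof}

\subsection{Supports}
The Jacobi fields of a special sphere $S$ form the five-dimensional space $\mathcal Q_S$ of harmonic quadratic forms. We say that $p_0,\dots,p_5\in S$ are in \emph{general position} if no nonzero $q\in\mathcal Q_S$ vanishes at five of them. Then there are unique numbers $\sigma_j$, all nonzero, such that
\begin{equation}\label{eq:stress}
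q(p_0)+\sum_{j=1}^5\sigma_jq(p_j)=0\qquad\text{for all }q\in\mathcal Q_S .
\end{equation}

\begin{Definition}
A \emph{support} of a pointed special sphere $(S,p_0)$ is a finite tree of spheres with root $S$, defined recursively. It consists of points $p_1,\dots,p_5\in S$ with $\mu(p_j)\ne0$ such that $p_0,\dots,p_5$ are in general position, and one of the following holds:
\begin{enumerate}
\item[(a)] $S\in\mathcal S_0$, $\Im\Pi(p_j)=0$ for $j\geq1$, and $D_S$ contains none of $p_0,\pm p_1,\dots,\pm p_5$. In this case $S$ is called a \emph{leaf}.
\item[(b)] For each $j\geq 1$ we are given a special sphere $S_j\ne S$ through $p_j$ and a support of $(S_j,p_j)$.
\end{enumerate}
\end{Definition}

\begin{Lemma}\label{lm:support}
Every pointed special sphere has a support. Every support extends to a continuous family of supports of all nearby pointed spheres.
\end{Lemma}
\begin{proof}
The second statement follows by induction. On a leaf we let the $p_j$ follow the nonsingular cubic. In case (b) we move each $S_j$ with $p_j$ by an element of $\SU$ near $1$.

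Consequently the set $O$ of points $p_0$ for which some $(S,p_0)$ has a support is open. The conditions of general position and $\mu(p_j)\neq0$ can be met by choosing the $p_j$ successively outside finitely many conics. For $S\in\mathcal S_0$ the set $\{\Im\Pi=0\}$ contains a connected curve invariant under $-1$. This curve has an arc outside $D_S\cup(-D_S)$, and the arc meets every conic in a finite set. Hence $O\neq\emptyset$.

Suppose that $S$ meets $O$, and let $p_0\in S$ be arbitrary. We choose the $p_j$ in $S\cap O$, and by openness we can take $S_j\ne S$. Thus $(S,p_0)$ has a support, and $S\subset O$. Two Hermitian orthogonal unit vectors lie on a common special sphere, and any two vectors of $\C^3$ are orthogonal to a third. Therefore $O=N$, and the first statement follows.
\end{proof}

\section{Approximate solutions}\label{sc:approx}
In this section we describe two constructions of almost special twisted surfaces. The first adds cross-caps to a nondegenerate surface. The second starts from an arbitrary special surface with boundary. All estimates $O(\cdot)$ in this section include the derivatives of every order in the metric $\rho^{-2}g$.

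\subsection{Ends and necks}\label{ssc:neck}
Let $p$ be a point of a special surface, $r$ the distance from $p$, and $|\tau|\asymp\e^2$. An \emph{end of charge $\tau$} at $p$ is a Legendrian annulus which, over $\{r\asymp\e^{3/4}\}$, is the normal graph of
\begin{equation}\label{eq:end}
\tau\log r+c+O(\e^{9/4}),\qquad c=O(\e^2L).
\end{equation}
Let $u_0$ be a solution of $\J u_0=2\pi\tau\delta_p$ near $p$ with $u_0-\tau\log r=O(\e^2L)$. Then $u_0=\tau\log r+c'+O(\e^2Lr)$. If $c=c'$, we \emph{attach} the end to the normal graph of $u_0$ by interpolating between the two functions on $\{\e^{3/4}\le r\le2\e^{3/4}\}$. If $\mu_\xi(p)\neq0$, we can always arrange $c=c'$ by first moving the end by $\exp((c'-c)\xi/\mu_\xi(p))$. Indeed, this changes \eqref{eq:end} by $c'-c+O(\e^2Lr+\e^4L^2/r)$. On $\{r\geq\e^{3/4}\}$ we take $\rho\asymp r$. There \eqref{eq:angle} and \eqref{eq:quad} give
\begin{equation}\label{eq:error}
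\rho^2\theta=O(\e^{9/4}).
\end{equation}
Here $\theta$ denotes the small representative of the angle modulo $\pi$.

Next, let two special surfaces meet at $z$ with tangent planes $V,V'$ as in \eqref{eq:pair}. Put $\lambda=1/(2\sin\varphi)$ and use the chart
\[
(x,y,a)\longmapsto e^{ia}\big(\sqrt{1-|w|^2}\,z+w\big),\qquad
w=(x_1+\lambda e^{i\varphi}y_1)v_1+(x_2-\lambda e^{-i\varphi}y_2)v_2 .
\]
In this chart $\eta=\d a+\frac12(x\cdot\d y-y\cdot\d x)$. For symmetric $B$, the determinant of the plane $y=Bx$ in $\HH_z$ has imaginary part $\pm\frac12\tr B$. If $\tr B=0$, this plane is special and $x$ is a conformal coordinate on it. The \emph{neck} is the Legendrian lift of the Lagrangian catenoid,
\begin{equation}\label{eq:neck}
y=\tau\frac{x}{|x|^2},\qquad a=\tau\log\frac{|x|}{\sqrt{|\lambda\tau|}},\qquad |x|,|y|\lesssim\e^{3/4}.
\end{equation}
Its scale is $\rho\asymp|x|+|y|$ and its angle is $O(\rho)$, so \eqref{eq:error} holds on it. The two surfaces are graphs of functions $O(r^3)$ over the spheres $\{y=0,a=0\}$ and $\{x=0,a=0\}$. By \eqref{eq:charts}, applied to $a\pm\frac12x\cdot y$, the two halves $|x|\ge|\lambda y|$ and $|x|\le|\lambda y|$ are ends of charges $\tau$ and $-\tau$.

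If $\mu(z)\ne0$, each half can be moved by $T$ and attached as above. The circle $|x|=|\lambda y|$ then becomes a seam. In the same way we can join two points $p,p'$ with $\f(p)=t\f(p')$ for some $t\in T$, provided that $\mu(p)\neq0$ and that the tangent planes of $\f$ and $t\f$ at these points are different.

\subsection{Opening of sites}\label{ssc:open}
Let $\Lambda$ be nondegenerate. Let $X$ be a finite set of sites with $X\cap\iota X=\emptyset$, and let $\mu_\xi\neq0$ on $X$. For $s\in X$ we have $\f(s)=t_s\f(\iota s)$, and we join $s$ to $\iota s$ by a neck.

The fixed plane of $t_s\kappa$ in $\HH_{\f(s)}$ has angle $\pi/2$. So it has an orthonormal basis $e_1,e_2$ such that $v_j=e^{i\varphi_j}e_j$ span the tangent plane at $s$, with $\varphi_1+\varphi_2\equiv\pi/2$ modulo $\pi$. Then \eqref{eq:pair} holds with $\varphi=-2\varphi_1$, and $t_s\kappa$ acts in the chart by
\[
(x,y,a)\longmapsto(\lambda y,\lambda^{-1}x,-a).
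\]
It preserves \eqref{eq:neck} and acts on it by $x\mapsto\lambda\tau x/|x|^2$. We choose $\tau=\tau_s=-\e^2/\lambda$, so that this action has no fixed point. We attach one half of the neck at $s$ to the normal graph of
\[
u_0=2\pi\sum_{s\in X}\tau_sG(\cdot,s),
\]
using the direction $\xi$, and we attach its image under $\kappa$ at $\iota s$. The result is a twisted surface which satisfies \eqref{eq:error}. In the quotient $\Lambda/\iota$ we have added one cross-cap for each site.

\subsection{A closed Legendrian extension}
Let $M$ be a connected noncompact surface, $\f:M\to N$ a special immersion, and $K\subset M$ compact. Choose compact connected smooth domains with $K\subset\operatorname{int}K_0$ and $K_0\subset\operatorname{int}K_1$. By strict domain monotonicity we may assume that $6$ is not a Dirichlet eigenvalue of $K_0$ or of $K_1$.

\begin{Lemma}\label{lm:extend}
The restriction of $\f$ to a neighbourhood of $K_0$ extends to a Legendrian immersion of a closed connected oriented surface $\Sigma$ with $e^{i\theta}\neq-1$ everywhere.
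\end{Lemma}
\begin{proof}
Let $\delta\geq0$ be a defining function for the boundary of $K_1$. Let $\J\psi_0$ be a constant so large that $\J(\psi_0+\delta^{3/2})\gtrsim\delta^{-1/2}$. Let $\chi$ vanish near $K_0$ and equal $1$ near $\partial K_1$. For small $\e_0>0$ consider the normal graphs of
\[
u_-=\e_0\chi\cdot(\psi_0-\delta^{3/2}),\qquad u_+=\e_0(\psi_0+\delta^{3/2}).
\]
With $\pm\sqrt\delta$ as a coordinate, they form a smooth Legendrian immersion of the double $\Sigma$ of $K_1$. We orient $\Sigma$ by the graph of $u_-$.

The determinant $\det(\f_u,\partial_1\f_u,\partial_2\f_u)$ is affine in $\nabla^2u$ and $\det\nabla^2u$, with coefficients that depend smoothly on the $1$-jet of $u$. For $u=u_\pm$ and an orthonormal frame it therefore equals
\[
1+\tfrac i2\J u_\pm+O(\e_0^2\delta^{-1/2})+\text{a real term }O(\e_0).
\]
Its imaginary part is nonzero on the graph of $u_+$, and on the graph of $u_-$ in a fixed neighbourhood of $\partial K_1$. Along $\partial K_1$ the argument tends to $\pm\pi/2+O(\e_0)$. On the rest of the graph of $u_-$ the determinant is close to $1$.
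\end{proof}

We fix this extension and denote it again by $\f$. Its angle $\theta_0$ has values in $(-\pi,\pi)$ and support in the interior of $\Omega=\Sigma\setminus\operatorname{int}K_0$. Put $\varphi=(\pi-\theta_0)/2\in(0,\pi)$. The plane $e^{i\varphi}\d\f(T_p\Sigma)$ is special. Let $S_p$ be the special sphere tangent to it. The map
\[
(p,w,a)\longmapsto e^{ia}\Big(\sqrt{1-|w|^2}\,\f(p)+e^{i\varphi}\d\f(w)\Big),\qquad w\in T_p\Sigma,
\]
pulls $\eta$ back to $\d a-y$, where $y=2\sin\varphi\,g(w,\cdot)+O(|w|^2)$ belongs to $T^*_p\Sigma$. This gives a contact chart on a neighbourhood of the zero section of $T^*\Sigma\times\R$, in which the fibre $T_p^*\Sigma\times\{0\}$ lies on $S_p$.

At a point of the zero section consider the plane $\{v+e^{i\varphi}Bv\}$, where $B$ is symmetric. The imaginary part of its determinant and its metric are
\begin{equation}\label{eq:frozen}
\sin\varphi\,(\tr B+2\cos\varphi)\qquad\text{and}\qquad(1-\det B)\,I+(\tr B+2\cos\varphi)B .
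\end{equation}
For the graph of $\d h$, the matrix $2\sin\varphi\, B$ is the Hessian of $h$. Thus, with frozen coefficients, the graph is special if and only if
\begin{equation}\label{eq:Poisson}
\Delta h=-2\sin\theta_0 ,
\end{equation}
and then its projection to $\Sigma$ is conformal. This holds for Hessians of any size.

\subsection{Perforation}\label{ssc:perf}
We now solve \eqref{eq:Poisson} approximately, by a small function with many logarithmic poles. Every open Riemann surface admits a holomorphic immersion into $\C$ \cite{GN}. Let $\zeta$ be such an immersion of a neighbourhood of $\Omega$, scaled so that the metric is $e^\omega|\d\zeta|^2$ with $\omega\le0$. Put $F=\pi^{-1}e^\omega\sin\theta_0$ and $F_0=1+\max|F|$. Choose $\psi\in C_c^\infty(\C)$ with $\psi(i\zeta)=\psi(\zeta)$ and $\sum_{n\in\Z[i]}\psi(\zeta-n)=1$. The functions
\[
h_1=\log|\zeta|-\psi*\log|\zeta|,\qquad h_2=\log|1-(3\zeta)^{-4}|
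\]
are harmonic near infinity, tend to zero there, and are invariant under multiplication by $i$. Hence they are $O(|\zeta|^{-4})$. Define
\[
h=\e^2\sum_{n}\big(F(n)h_1+F_0h_2\big)\Big(\frac{\zeta-\zeta(n)}{\e}\Big).
\]
The sum runs over the points $n\in\Omega$ with $\zeta(n)\in\e\Z[i]$. Each term is cut off at a small fixed distance from $n$, so that $h=0$ on $K$.

The poles of $h$ have mutual distances $\gtrsim\e$. Their coefficients $\tau_p$ are $\e^2F_0$ or $\e^2(F(n)-4F_0)$, so $|\tau_p|\asymp\e^2$. Let $\ell$ be the distance from the set of poles. Summing the decay estimates, we obtain $|\nabla^kh|\lesssim\e^4\ell^{-2-k}$ where $\ell\gtrsim\e$. Near a pole $p$, with $x=\zeta-\zeta(p)$, we have
\begin{equation}\label{eq:pole}
h=\tau_p\log(|x|/\e)+h_0,\qquad|\nabla^kh_0|\lesssim\e^{2-k}.
\end{equation}
Away from the poles, $\Delta h+2\sin\theta_0$ is $O(\e)$ where $\ell\lesssim\e$, because the translates of $\psi$ sum to one. Elsewhere only the cut-off errors remain, and they add up to $O(\e^4)$.

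Consider the graph $\{a=h,\ y=\d h\}$ over $\{\ell\gtrsim\e^{5/4}\}$. Its scale is $\rho\asymp\ell+\e^2/\ell$. We compare each tangent plane with the plane at the zero section that has the same description in the coordinate $\zeta$. Their angles, and the ratios of their metrics, agree up to $O(|h|+|\d h|)$. By \eqref{eq:frozen}, the angle of the graph is $O(\rho)$ where $\ell\lesssim\e$, and $O(\e^4\rho^{-3})$ elsewhere. So \eqref{eq:error} holds. For the same reason
\begin{equation}\label{eq:conf}
\text{the projection to $\Sigma$ is conformal up to $O(\e^{3/4})$, and }\ \rho^{-2}g\asymp\ell^{-2}g_\Sigma .
\end{equation}

By \eqref{eq:pole} we have $y=\tau_px/|x|^2+O(\e)$ near $p$. For $|y|\gg\e$ the surface is therefore a graph over the fibre $S_p$, with the generating function
\[
h-x\cdot y=-\tau_p\log|y|+\text{const}+O(\e^3/|y|).
\]
The constant is $O(\e^2L)$. By \eqref{eq:charts} this is an end of charge $-\tau_p$ at $\f(p)\in S_p$.

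For each pole choose a support of $(S_p,\f(p))$. By Lemma \ref{lm:support} these supports can be taken from finitely many compact families, independent of $\e$. We regard all their spheres as disjoint abstract surfaces, and we assign charges recursively, starting with $-\tau_p$ at the point $p_0$ of the root. Suppose that $S$ has the charge $\tau$ at $p_0$. If $S$ is not a leaf, we put the charge $\sigma_j\tau$ at $p_j\in S$ and the opposite charge at $p_j\in S_j$. If $S$ is a leaf, we put the charge $\sigma_j\tau/2$ at each of $\pm p_j$. All charges have modulus $\asymp\e^2$.

By \eqref{eq:stress}, the charges on each sphere annihilate $\mathcal Q_S$. Hence each sphere has a solution $u_0$ of $\J u_0=0$ with exactly these logarithmic poles and with regular part $O(\e^2)$. On the root we add an element $O(\e^2L)$ of $\mathcal Q_S$ so that its constant at $p_0$ matches that of the end, and we attach the end. Then we join each sphere to its spheres $S_j$ by necks.

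Finally we take a second copy of the whole surface, let $\iota$ exchange the two copies, and map the second one by $\kappa\circ\f\circ\iota$. Its charges have the opposite signs. On a leaf we have $\Im\Pi(p_j)=0$, so $p_j=t\kappa(-p_j)$ for some $t\in T$, and $t\kappa S\neq S$. Thus we can join $p_j$ to $\iota(-p_j)$ by a neck. We join $\iota p_j$ to $-p_j$ by the image of this neck under $\kappa$. The result is a connected twisted surface which contains $\f|_K$ and satisfies \eqref{eq:error}.

\section{Exact solutions}
In this section we correct the surfaces of Section \ref{sc:approx} to nondegenerate twisted surfaces. The main point is a bound for the inverse of $\J$ which holds although the number of necks is unbounded. We fix $\nu=1/20$.

\subsection{The Jacobi operator on the ends}
We extend each end into the adjacent surface up to a small fixed radius. On it we now let $r$ denote $|x|$ or the appropriate constant multiple of $|y|$. Where $r\geq\e^{3/4}$, this agrees with the distance used before, up to a factor $1+O(r+\e^{1/3})$.

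\begin{Lemma}\label{lm:neck}
Suppose that $\|u\|_2\lesssim1$ and $|\rho^2\J u|\lesssim\e^\nu+\rho$. Then on the end at any attaching point $p$,
\begin{equation}\label{eq:expand}
u=\alpha_p+\beta_p\log r+O\big(r^{1/2}+(\e/r)^{1/2}+\e^{\nu/2}\big)
\end{equation}
in the $C^1$-norm of $\rho^{-2}g$, where $\alpha_p=O(1)$ and $\beta_p=O(1/L)$. If $p$ and $p'$ are joined by a neck, then the term $(\e/r)^{1/2}$ can be omitted, and
\begin{equation}\label{eq:Ohm}
\beta_{p'}=-\beta_p,\qquad 2L\beta_p=\alpha_p-\alpha_{p'}+O(1/L).
\end{equation}
\end{Lemma}
\begin{proof}
An extended neck is a cylinder of length $2L+O(1)$, with the complex coordinate $\log x$ on one half and $\log(\tau y/|y|^2)$ on the other. The end at a pole of $h$ is a cylinder of length $L+O(1)$, with the coordinate $\log y$. Let $\sigma$ be the distance from the boundary of the cylinder. In both cases the induced conformal structure differs from the flat one by $O(e^{-\sigma}+\e^\nu)$. So the flat Laplacian of $u$ is $O(e^{-\sigma}+\e^\nu)$.

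Integrating twice from the middle, we see that the mean of $u$ over the circles is an affine function of $\log r$, up to $O(e^{-\sigma}+\e^\nu L^2)$. The $L^2$-norm $n$ of the remaining part of $u$ on these circles satisfies $n''\geq n-O(e^{-\sigma}+\e^\nu)$ where it is positive. By comparison, $n\lesssim e^{-\sigma/2}+\e^\nu$. Interior estimates now give \eqref{eq:expand}, and the bounds for $\alpha_p,\beta_p$ hold because $u$ is bounded. On a neck the two radii have the product $|\lambda\tau|\asymp\e^2$, which gives \eqref{eq:Ohm}.
\end{proof}

Suppose that $u$ converges, as $\e\to0$, on a punctured neighbourhood of $p$. If the limit is a Jacobi field there, then it is bounded and extends smoothly over $p$. By \eqref{eq:expand}, $\alpha_p$ converges to its value at $p$.

\subsection{The linear estimate}
\begin{Proposition}\label{prp:linear}
On the surfaces of Sections \ref{ssc:open} and \ref{ssc:perf}, for small $\e$, every odd function satisfies
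\[
\|u\|_2\le\e^{-\nu}\|\rho^2\J u\|_0 .
\]
\end{Proposition}
\begin{proof}
Otherwise there is a sequence $\e\to0$ with odd functions such that $\|u\|_2=1$ and $\|\rho^2\J u\|_0\le\e^\nu$. By the Schauder estimates it suffices to show that $\sup|u|\to0$. We pass to subsequences when necessary.

In the case of Section \ref{ssc:open}, $u$ converges away from the sites to an odd Jacobi field on $\Lambda$, which is zero. Hence all $\alpha_p$ tend to zero, and by Lemma \ref{lm:neck} $u$ tends to zero on the necks as well.

Now consider the case of Section \ref{ssc:perf}. We identify the graph of $h$ with a subset of $\Sigma$, write $\delta$ for the distance from $\Omega$, and put
\[
m=\sup\{|u|\;:\;\ell\geq\e^{6/5},\ \delta\le\e^{1/2}\}.
\]

\emph{Step 1: The supports.} For a pole $p$, let $\alpha_p,\beta_p$ be the coefficients of its end, and put $m_p=\alpha_p-L\beta_p$. Evaluating \eqref{eq:expand} at $r=L\e$ gives $|m_p|\le m+o(1)$.

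Take any sequence of poles. We may assume that their supports converge, that $\alpha_p\to\alpha_*$ and $m_p\to m_*$, and that on each sphere $S$ of the support $u$ converges to some $q_S\in\mathcal Q_S$. Outside the discs $\{r<\e^{1/2}\}$ the metric differs from that of $S$ by $O(\e L)$. Green's formula on this part of $S$ and \eqref{eq:expand} give
\[
\sum_{p'}\beta_{p'}\,q(p')=O(\e^{\nu/2})
\]
for bounded $q\in\mathcal Q_S$, where $p'$ runs over the attaching points of $S$. We multiply by $L$, let $q$ tend to $q_S$, and sum over the spheres of the support. At the points $\pm p_j$ of a leaf, \eqref{eq:Ohm} gives $L\beta_{\pm p_j}\to q_S(p_j)$, because $u$ is odd and $q_S(-p_j)=q_S(p_j)$. Using \eqref{eq:Ohm} also on the other necks, we find
\[
\alpha_*(\alpha_*-m_*)+E=0,
\]
where
\[
E=\frac12\sum_{S\text{ not a leaf}}\ \sum_{j=1}^5\big(q_S(p_j)-q_{S_j}(p_j)\big)^2+2\sum_{S\text{ a leaf}}\ \sum_{j=1}^5q_S(p_j)^2 .
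\]
The quadratic form $E$ is positive definite, by general position and induction from the leaves. By compactness, $E\geq c\max_S\sup|q_S|^2\ge c\,\alpha_*^2$ with a fixed $c>0$. Hence
\begin{equation}\label{eq:contract}
|\alpha_*|\le\frac{|m_*|}{1+c},\qquad \sup|q_S|\le c^{-1/2}|m_*| .
\end{equation}
On the circle $\ell=\e^{6/5}$ around $p$ we have $r\asymp\e^{4/5}$, and so $u=\frac15\alpha_p+\frac45m_p+o(1)$ there. The sequence of poles was arbitrary. Therefore there is a constant $\gamma<1$ such that
\begin{equation}\label{eq:circles}
|u|\le\gamma m+o(1)\qquad\text{uniformly on }\{\ell=\e^{6/5}\}.
\end{equation}

\emph{Step 2: A barrier.} Let $\Sigma'=\{\ell\geq\e^{6/5},\ \delta\le\delta_0\}$ with a small fixed $\delta_0$. By \eqref{eq:conf} we have $|\Delta_\Sigma u|\lesssim(\e^\nu+\rho^2)\ell^{-2}$ on $\Sigma'$. Let $b_1$ be a smoothing, at the scale $\e$, of $\max(\delta,\e)^\nu$, equal to $\delta^\nu$ for $\delta\ge2\e$. Put
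\[
b_2=-\sum_{\text{poles }p}\Big(\log_+\frac{c_1\e}{|\zeta-\zeta(p)|}\Big)^3 ,
\]
where $c_1$ is a large constant and each term is supported near its pole. This function is of class $C^2$ and superharmonic on $\Sigma'$, and $|b_2|\lesssim L^3$. Moreover,
\begin{align*}
|\Delta_\Sigma u|&\lesssim\delta^{\nu-2}\lesssim-\Delta_\Sigma b_1&&\text{where }\delta\geq2\e,\\
|\Delta_\Sigma u|+|\Delta_\Sigma b_1|&\lesssim\e^\nu\ell^{-2}\lesssim-\e^\nu\Delta_\Sigma b_2&&\text{where }\delta\le2\e .
\end{align*}
Choose $c_2\geq\delta_0^{-\nu}$ large, and then $c_3$ large. By \eqref{eq:circles} and the maximum principle,
\[
|u|\le\gamma m+o(1)+c_2b_1+c_3\e^\nu\big(b_2-\min_{\Sigma'}b_2\big)\le\gamma m+c_2\delta^\nu+o(1)\qquad\text{on }\Sigma'.
\]
In particular $m\le\gamma m+o(1)$, that is, $m\to0$.

\emph{Step 3: Conclusion.} In the interior of $K_0$ the function $u$ converges to a Jacobi field which is bounded by $c_2\delta^\nu$ near $\partial K_0$. It vanishes by the choice of $K_0$. Together with Step 2 this shows that $u\to0$ uniformly on $\{\ell\geq\e^{6/5}\}$. By \eqref{eq:contract} and Lemma \ref{lm:neck}, $u\to0$ uniformly on all spheres, ends and necks.
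\end{proof}

\subsection{The nonlinear equation}
Since $\J$ is self-adjoint, Proposition \ref{prp:linear} shows that it is invertible on odd functions. By the Schauder estimates, $\|u\|_{k+2}\lesssim\e^{-\nu}\|\rho^2\J u\|_k$ for every $k$. Note that $\frac94=2+5\nu$. By \eqref{eq:error}, \eqref{eq:quad} and $\rho\gtrsim\e$, the map
\[
u\longmapsto-\J^{-1}\big(2\theta+\mathcal R(u)\big)
\]
sends $0$ to a function of norm $O(\e^{2+4\nu})$, and it has the Lipschitz constant $O(\e^{2\nu})$ on the ball
\begin{equation}\label{eq:ball}
\|u\|_{k+2}\le\e^{2+3\nu}
\end{equation}
of odd functions. The normal graph of its fixed point is a special twisted surface $\Lambda_\e$. The correction changes the coefficients of $\rho^2\J$ by $O(\e^{3\nu})$. So $\Lambda_\e$ is nondegenerate, and Lemma \ref{lm:neck} remains valid on it. In the case of Section \ref{ssc:perf} the number of leaves tends to infinity, and their control discs persist. We have thus proved the following theorem.

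\begin{Theorem}\label{thm:twisted}
Let $\f:M\to N$ be a special immersion of a connected noncompact surface, and let $K\subset M$ be a compact smooth domain. Then $\f|_K$ is a smooth limit of restrictions of connected nondegenerate twisted surfaces which contain $K$ in the complement of their seams. Each of these surfaces has nine control discs, which together with their images under $\iota$ are disjoint from each other and from $K$.
\end{Theorem}

In the case of Section \ref{ssc:open} we say that $\Lambda_\e$ is obtained by \emph{opening $X$ in the direction $\xi$}. It converges smoothly to $\Lambda$ away from $X\cup\iota X$. The old jumps are unchanged, and the new jump at $s\in X$ lies in $t_s^{\pm1}\exp(\R\xi)$. Let $u_s$ be the Hamiltonian of the variation of this jump in the direction $\xi$.

\begin{Proposition}\label{prp:open}
The following statements hold as $\e\to0$.
\begin{enumerate}
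\item The Green function of $\Lambda_\e$ converges to $G$, smoothly away from $X\cup\iota X$ and from its poles.
\item $Lu_s$ converges to a nonzero multiple of $G(\cdot,s)$, smoothly away from $X\cup\iota X$.
\item Suppose that $C=\exp(\R\xi)$ is a circle which contains $t_s$. Then the neck at $s$, extended to a small fixed radius, projects to an embedded annulus in $N^*/C$.
\end{enumerate}
\end{Proposition}
\begin{proof}
Let $u$ be odd, and let $\J u$ be bounded in $C^1$ with support in a fixed compact set disjoint from $X\cup\iota X$. Then $\|u\|_2$ is bounded. Otherwise we divide by $\|u\|_2$ and repeat the first case in the proof of Proposition \ref{prp:linear}. We apply this to the Green function minus a cut-off local fundamental solution. Every limit is then a Green function of $\Lambda$, which proves (1).

For (2), cut off $\frac12\mu_\xi$ at a fixed radius, and add it to $u_s$ with opposite signs on the two sides of the seam at $s$. With the right choice of signs we get a smooth odd function $u$ to which the remark above applies. So $u_s$ is bounded, and it tends to zero away from the sites because $\Lambda$ is nondegenerate. The coefficients of $u$ therefore satisfy $\alpha_s\to\pm\frac12\mu_\xi(s)$ and $\alpha_{s'}\to0$ for the other $s'\in X$. By \eqref{eq:Ohm}, $L\beta_s$ and $L\beta_{s'}$ have the same respective limits. On each end, $u-u_s$ is constant up to $O(r+\e^2L)$. Hence Green's formula on $\Lambda$ minus the discs $\{r<\e^{1/2}\}$ gives
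\[
u_s=2\pi\sum_{s'\in X}\beta_{s'}G(\cdot,s')+O(\e^{\nu/2})
\]
on compact sets. This proves (2).

For (3), note that $\mu_\xi(s)\neq0$ identifies $\HH_{\f(s)}$ with the tangent space of $N^*/C$. Consider the part of the projected annulus at distance $\asymp r$ from the image of $s$, where $\e\lesssim r\ll1$, and magnify it by $1/r$. The chart, the translations by $C$, the interpolation and the correction \eqref{eq:ball} produce relative errors $O(r+\e^{3\nu})$. So this part is $C^1$-close to a part of the catenoid $y=\tau r^{-2}x/|x|^2$, or of the transversal planes $V\cup V'$, away from the origin. These models form a compact family of embedded surfaces.
\end{proof}

\section{Closing conditions and embeddedness}\label{sc:closing}
In this section we make the monodromy finite while avoiding self-intersections, and we prove the main theorem. We first reduce the jumps to a circle $C\subset T$ and put the surface in general position in the four-manifold $N^*/C$. Then only finitely many conditions remain.

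\subsection{Ample sets of sites}
\begin{Definition}
A family of odd Jacobi fields is \emph{ample} on an $\iota$-invariant set $E\subset\Lambda$ if its span realizes
\begin{enumerate}
\item the $3$-jet of every local Jacobi field at every $p\in E$, and
\item every pair of $1$-jets at every $p,p'\in E$ with $p'\neq p,\iota p$.
\end{enumerate}
A finite set $X$ of sites is \emph{ample} if the functions $G(\cdot,s)$, $s\in X$, are ample on $\Lambda\setminus(X\cup\iota X)$.
\end{Definition}

On a compact set, (1) implies (2) for all pairs with $p'$ sufficiently close to $p$ or to $\iota p$, uniformly under small perturbations. Indeed, after rescaling by the distance of the two points, (1) yields in the limit all harmonic polynomials of degree at most three. By complex Hermite interpolation these have arbitrary $1$-jets at two points. The remaining pairs form a compact set. Thus ampleness on a compact set is stable under small smooth perturbations of the fields and of the surface, and it is inherited by some finite subfamily.

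\begin{Lemma}\label{lm:ample}
Let $\Lambda$ be connected and nondegenerate. Let $D_1,D_2,D_3$ be control discs with disjoint images in $\Lambda/\iota$, and let $I_j\subset\partial D_j$ be open arcs. Then $I_1\cup I_2\cup I_3$ contains an ample set of sites, which stays ample under small changes of the jumps and of the sites.
\end{Lemma}
\begin{proof}
Let $E_j$ be the complements of disjoint invariant open neighbourhoods of $D_j\cup\iota D_j$. Let $\Phi$ be a linear combination of derivatives at two points $p,p'\in E_j$ which annihilates $G(\cdot,s)$ for all sites $s\in I_j$. The function $u(s)=\Phi(G(\cdot,s))$ is a Jacobi field away from $p,p',\iota p,\iota p'$. It vanishes on $I_j$, hence on $\partial D_j$ by analyticity, and hence on $D_j$ by the eigenvalue condition. By unique continuation, $u$ is a distribution supported at the four points. Near $p$ and $p'$ we have $\Phi=\J u$, so $\Phi$ annihilates all local Jacobi fields.

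This shows that the functions $G(\cdot,s)$, $s\in I_j$, are ample on $E_j$. Finitely many of them suffice, and this is stable. Finally, any two points of $\Lambda$ lie in a common $E_j$.
\end{proof}

\subsection{Crossings}
Suppose that all jumps lie in a circle $C=\exp(\R\xi)\subset T$. Then $\f$ induces a single-valued map $\bar\f:\Lambda\to N/C$. A \emph{crossing} is a pair $p\neq p'$ with $\bar\f(p)=\bar\f(p')$. By \eqref{eq:pair}, a crossing in $N^*/C$ is transversal if and only if $\mu_\xi(p)\neq0$ and the two tangent planes, translated to the same point by $C$, are different. A site $s$ with $t_s\in C$ and $\mu_\xi(s)\neq0$ gives a transversal crossing $(s,\iota s)$. We call $s$ \emph{clean} if no third point has the same image.

\begin{Lemma}\label{lm:generic}
Suppose that the Hamiltonians of the variations of the jumps within $C$ are ample on a compact set $E$. Then for almost all nearby jumps in $C^m$ the following hold. The map $\bar\f|_E$ is an immersion into $N^*/C$, and its crossings are transversal. If $p\in E$ and $(p,\iota p)$ is a crossing, then no third point of $E$ has the same image.
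\end{Lemma}
\begin{proof}
We use local branches of $\f_t$ along the seams. By ampleness, the map which sends $(t,p)$ to the tangent plane of $\f_t$ at $p$ is a submersion into the seven-manifold of special planes. Likewise $(t,p,p')\mapsto(\f_t(p),\f_t(p'))$ is a submersion into $N\times N$ for $p'\ne p,\iota p$.

Let $W\subset N^*$ be the three-dimensional set of points fixed by an element of $C\kappa$. The following semialgebraic sets of special planes have codimension at least three:
\begin{itemize}
\item the planes at points of $N\setminus N^*$;
\item the planes tangent to an orbit of $C$;
\item the planes at points of $W$ where $\mu_\xi=0$;
\item the planes at points of $W$ which are invariant under the corresponding element of $C\kappa$.
\end{itemize}
By Sard's theorem almost every $\f_t$ avoids them. This gives the immersion property and the transversality of the crossings $(p,\iota p)$. For almost all $t$ the map of pairs is transversal to $\{(z,cz):z\in N^*,\,c\in C\}$, and it avoids the part of this set with $z\in W$, which has codimension six. This gives the remaining statements.
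\end{proof}

\subsection{The main theorem}
We are now able to prove the approximation theorem.

\begin{Theorem}\label{thm:main}
Let $M$ be a connected noncompact oriented surface, $f:M\to\CP$ a minimal Lagrangian immersion, and $K\subset M$ a compact smooth domain. Then there are closed connected oriented surfaces $M_n\supset K$ and minimal Lagrangian immersions $f_n:M_n\to\CP$ such that
\begin{enumerate}
\item $f_n|_K$ converges to $f|_K$ in $C^\infty$, and so do the Legendrian lifts,
\item the Legendrian lift $\f_n:M_n\to S^5/\Z_3$ of $f_n$ is an embedding.
\end{enumerate}
\end{Theorem}
\begin{proof}
We may assume that $K$ is connected. Let $\Lambda$ be given by Theorem \ref{thm:twisted} for the lift of $f$, with control discs $D_1,\dots,D_9$. We modify $\Lambda$ several times and keep the notation. Each modification changes $\f|_K$ as little as we wish, and it is taken small enough to preserve the open conditions obtained before. When sites are opened, their neighbourhoods are understood to include the new necks.

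\emph{Step 1: Three ample sets.} By Lemma \ref{lm:ample}, choose an ample set $X$ of sites on $D_1,D_2,D_3$, and choose $\xi_0$ with $\mu_{\xi_0}\ne0$ on $X$. Let $U_X$ be an invariant neighbourhood of $X$, so small that $\mu(\overline{U_X})$ contains none of the nonconstant curves $\mu(\partial D_j)$, $j\geq4$. We open $X$ in the direction $\xi_0$. By Proposition \ref{prp:open} (2), the Hamiltonians $u_s$, $s\in X$, are ample outside $U_X$. This remains true for the variations in all directions near $\xi_0$. On the new surface choose ample sets of sites $Y$ on $D_4,D_5,D_6$ and $Z$ on $D_7,D_8,D_9$ such that
\begin{equation}\label{eq:moment}
\mu(Y\cup Z)\cap\mu(\overline{U_X})=\emptyset .
\end{equation}

\emph{Step 2: Reduction to a circle.} Take $\xi_1$ near $\xi_0$ with $\mu_{\xi_1}\neq0$ on $Y\cup Z$. There are circles $C=\exp(\R\xi)$, with $\xi$ arbitrarily close to $\xi_1$, which are arbitrarily dense in $T$. By Lemma \ref{lm:deform} we can move all jumps into such a circle.

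At $s\in Y\cup Z$ the surface is transversal to the three-manifold swept out by the fixed spheres of $\exp(a\xi_1)t_s\kappa$, with $a$ near $0$. This intersection persists if $\xi_1$ is replaced by $\xi$ and $t_s$ by a nearby element of $C$. So, after moving the sites slightly, we have $t_s\in C$ for all $s\in Y\cup Z$. From now on all jumps stay in $C$, and these sites follow their transversal crossings $(s,\iota s)$.

We apply Lemma \ref{lm:generic} with $E=\Lambda\setminus U_X$. Together with \eqref{eq:moment}, it allows us to assume that all sites in $Y\cup Z$ are clean.

\emph{Step 3: General position.} Choose small invariant neighbourhoods $U_Y$ of $Y$ and $U_Z$ of $Z$ such that the pairs $(s,\iota s)$ are the only crossings which involve their closures. We open $Y$ in the direction $\xi$. By cleanness and Proposition \ref{prp:open} (3), $\bar\f$ embeds $\overline{U_Y}$ into $N^*/C$, and no crossing involves $\overline{U_Y}$. By Proposition \ref{prp:open} (2) we can apply Lemma \ref{lm:generic} with $E=\Lambda\setminus U_Y$.

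Now $\bar\f$ is an immersion of all of $\Lambda$ into $N^*/C$ with finitely many crossings, and all of them are transversal. Let $(p_j,p_j')$, $1\le j\le n_0$, be those different from the pairs $(s,\iota s)$, $s\in Z$. They lie outside $U_Y\cup U_Z$, where the functions $G(\cdot,s)$, $s\in Z$, are still ample by Proposition \ref{prp:open} (1). Hence for every $j$ there is $s_j\in Z$ with
\begin{equation}\label{eq:separate}
G(p_j,s_j)\neq G(p_j',s_j).
\end{equation}
If $p_j'=\iota p_j$, this just says that $G(p_j,s_j)\neq0$.

\emph{Step 4: Finite monodromy.} We open $Z$ in the direction $\xi$, with parameter $\e$. By Proposition \ref{prp:open} (3) exactly the $n_0$ crossings above remain, and $n_0$ does not depend on $\e$. We normalize $\xi$ so that $a\mapsto\exp(a\xi)$ identifies $\R/\Z$ with $C$. For nearby jumps $t\in(\R/\Z)^m$, the crossings define smooth functions $\phi_j$ by
\[
\f_t(p_j(t))=\exp(\phi_j(t)\xi)\,\f_t(p_j'(t)).
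\]
We differentiate with respect to the jump at $s_j$, denote this derivative by $\partial_j$, and apply $\eta$. The tangential terms drop out, and we obtain
\[
\mu_\xi(p_j)\,\partial_j\phi_j=u_{s_j}(p_j)-u_{s_j}(p_j').
\]
By \eqref{eq:separate} and Proposition \ref{prp:open} (2), $L\,\partial_j\phi_j$ has a finite nonzero limit. We fix $\e$ so small that
\[
0<|\partial_j\phi_j|<\frac1{n_0+1}\qquad(1\le j\le n_0)
\]
holds on a neighbourhood of the present jumps.

For large $n$ this neighbourhood contains a cubical grid of $(n_0+1)^m$ points of $\frac1n\Z^m$ with spacing $1/n$. Along each line of the grid in the direction $\partial_j$, the function $n\phi_j$ is strictly monotone and varies by less than $1$. So it is an integer at no more than one of the $n_0+1$ points of the line. In total, at most the fraction $n_0/(n_0+1)$ of the grid is excluded. Hence there is a choice of jumps in the finite group $H=\frac1n\Z/\Z$ such that no $\phi_j$ belongs to $H$.

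For this choice, the copies $c\f$, $c\in H$, fit together along the seams to a special immersion of a closed surface into $N^*$. Suppose that $c\f(p)=c'\f(p')$. If $p\ne p'$, this is a crossing with $\phi_j\in H$, which we have excluded. If $p=p'$, then $c=c'$, because $T$ acts freely on $N^*$. So the immersion is an embedding. Its component which contains $K$ projects to the required minimal Lagrangian surface.
\end{proof}

\begin{Corollary}
Let $\f:M\to S^5$ be a special Legendrian immersion of a connected noncompact surface. Then on every compact subset $\f$ is a smooth limit of pieces of closed connected embedded special Legendrian surfaces, that is, of links of special Lagrangian cones in $\C^3$ which are smooth away from the origin.
\end{Corollary}
\begin{proof}
Apply Theorem \ref{thm:main} to the projection of $\f$, with $K$ connected. For large $n$ the map $\f_n|_K$ has a lift to $S^5$ close to $\f|_K$. Take the component of the preimage of $\f_n(M_n)$ which contains this lift.
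\end{proof}

\begin{Corollary}
Let $(\omega,Q)$ be a solution of the elliptic Tzitz\'eica equation
\[
\omega_{z\bar z}+e^\omega-|Q|^2e^{-2\omega}=0,\qquad Q_{\bar z}=0
\]
on a simply connected domain in $\C$. Then on every compact subset $(\omega,Q)$ is a smooth limit of the metrics and cubic differentials of closed minimal Lagrangian surfaces in $\CP$, written in suitable holomorphic coordinates.
\end{Corollary}
\begin{proof}
These are the Gauss-Codazzi equations, so $(\omega,Q)$ belongs to a conformal minimal Lagrangian immersion \cite{DM}. Apply Theorem \ref{thm:main} on a large closed disc. The induced conformal structures converge smoothly. Hence there are isothermal coordinates which converge smoothly to $z$ in the interior.
\end{proof}

\begin{Remark}\label{rm:forms}
\mbox{}
\begin{enumerate}
\item One cannot ask for embeddedness in $\CP$. The given piece may have a transversal double point, and in any case a closed oriented embedded Lagrangian surface in $\CP$ is a torus.
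\item Theorem \ref{thm:main} fails for the other four real forms. There are no closed minimal surfaces in $\mathbb{CH}^2$, by the maximum principle. A closed affine sphere in $\R^3$ has an elliptic point, so it is definite, and by Blaschke's theorem it is an ellipsoid.

For the fifth real form, nonexistence is remarked in \cite[Section 1.4]{DK}. Here is a direct argument. Let $(\,,)$ be the indefinite Hermitian form. In null coordinates the horizontal lift satisfies $(\f,\f)=-1$, $(\f_u,\f_v)=e^\omega$ and $\f_{uv}=e^\omega\f$. For a constant vector $b$ the function $\phi=|(\f,b)|^2$ is globally defined. Expanding $b$ in the frame $\f_u,\f_v,\f$, we obtain
\[
\Box\phi=2e^{-\omega}\phi_{uv}=6\phi+2(b,b).
\]
For $(b,b)>0$ the right-hand side is positive, which is impossible on a closed surface.
\end{enumerate}
\end{Remark}

\end{document}
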